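\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\H{{\mathcal H}}
\def\C{{\mathfrak C}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\MM{{\mathbb M}}
\def\Om{\Omega}
\def\om{\omega}
\def\f{\varphi}
\def\e{\varepsilon}
\def\Tr{\operatorname{Tr}}
\newcommand{\ev}[1]{\langle #1\rangle}

\title{\Huge The Bekenstein bound for the\\ von Neumann entropy in QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a mixed state of a quantum field theory, in two or more space dimensions, that coincides with the vacuum outside a ball of radius $R$. We prove that its von Neumann entropy $S$ and its energy $E$ satisfy $S\le 2\pi(1+\e)RE+K(1+c)$. Here $c$ is the size of the two-point function of the stress-energy tensor, and $K$ depends only on $\e$ and on the dimension. The linear dependence on $c$ is optimal. In a conformal theory, $S\le K(RE+1+c)$ holds for all states on a sphere of radius $R$, so the partition function converges below a universal temperature.

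No phase space condition is assumed. On the way, we bound the vacuum mutual information of two balls linearly in $c$, and show that the split property alone makes it finite.
\end{abstract}

\section{Introduction}
In 1981 Bekenstein \cite{B81} proposed that the entropy of a system of radius $R$ and energy $E$ obeys
\begin{equation}\label{Bek}
S\le 2\pi R\,E\,.
\end{equation}
The entropy meant here is the statistical one, so \eqref{Bek} limits the number of states that fit in a ball. It was soon objected \cite{UW} that this number can be raised at will, at fixed $R$ and $E$, by adding species of particles.

The established versions of \eqref{Bek} avoid this \emph{species problem} by using a different entropy. Casini \cite{Ca08} bounded the vacuum-subtracted entropy of a region by its modular energy. Longo \cite{L25} proved \eqref{Bek} for the vacuum relative entropy of a localized vector state, and this was extended in \cite{HL25,HLM}; see \cite{BC13,HW} for related formulations. These bounds hold even with infinitely many species, so they do not count states.

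The counting problem has a natural formulation, studied by Olum \cite{Ol} and Page \cite{P08}. A density matrix $\rho$ on the vacuum Hilbert space is \emph{localized} in a ball $B$ if it agrees with the vacuum on the commutant of the local algebra $\A(B)$. One asks for a bound on $S(\rho)=-\Tr\rho\log\rho$ in terms of the mean energy $E$. Locality and positivity of the energy give none, and in algebraic Quantum Field Theory bounds on the number of local states are postulated, as compactness or nuclearity conditions \cite{HS,BuW}.

We show that the stress-energy tensor is the missing ingredient. Let the space dimension be $d\ge2$, and let $c$ be the least constant such that
\[
\|\chi_{[0,E]}(P)\,T_{01}(0)\Om\|^2\le c\,E^{2d+2}\,,\qquad E>0\,,
\]
with $P$ the Hamiltonian and $\Om$ the vacuum vector. In a conformal theory, $c$ is the central charge $C_T$ up to normalization. For $n$ free scalar fields of arbitrary masses, $c$ is of order $n$. We shall prove that every state localized in a ball of radius $R$ satisfies
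\begin{equation}\label{main0}
S(\rho)\le 2\pi(1+\e)R\,E+K(1+c)\,,
\end{equation}
where $K$ depends on $d$ and $\e>0$, but not on the model or on $R$. So the species enter only through an additive term, comparable to a Casimir energy $c/R$. Such a term is necessary. For conformal theories, we deduce that \eqref{Bek} holds as it stands once $RE\ge K(1+c)$.

In the conformal case we also remove the localization. For \emph{every} state of the theory on a sphere of radius $R$,
\begin{equation}\label{all0}
S(\rho)\le K\,(R\,E+1+c)\,,
\end{equation}
with $K$ depending only on $d$. Thus the conformal Hamiltonian has at most $e^{K(E+1+c)}$ states below $E$. In particular, the convergence of the partition function at low temperature, usually taken as an axiom, is a theorem.

Both bounds rest on an estimate of the vacuum correlations. We prove that the mutual information of two separated balls is at most $K(1+c)$. The same method shows that the split property implies its finiteness, which answers for such regions a question of Xu \cite{X18}. The closest results we know concern diffeomorphism covariant nets on the circle. These are split \cite{MTW}, satisfy the trace class condition by a theorem of Henriques and Tener, and have finite mutual information; see \cite{X26}. The proofs use the Virasoro symmetry, which is absent here. We take from \cite{MTW} the idea of deforming the vacuum into a product state by moving one of the two regions.

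Our hypothesis on the stress-energy tensor is a Ward identity between vacuum vectors. We need neither its selfadjointness nor any energy inequality. Optimality and limitations are discussed in the last section.

\section{Preliminaries}
Throughout, $\Om$ is a unit vector of a Hilbert space $\H$, $\om$ is its state, and $X^\circ=X-\om(X)$. For a selfadjoint operator $A$ and a unit vector $\xi$, we denote by $\ev{A}_\xi$ the mean of the spectral measure. As in \cite{L25}, it is \emph{well-defined} if its positive or its negative part is finite. We define $\ev{A}_\rho$ similarly for a density matrix $\rho$.

We write $\Delta_M$ for the modular operator of a von Neumann algebra $M$ with respect to $\Om$, and $\Delta(\cdot/\cdot)$ for Connes' spatial derivative. If $\xi$ gives the states $\f$ on $M$ and $\f'$ on $M'$, and the support of $\sigma$ contains that of $\f$, then
\begin{equation}\label{Sdef}
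S(\f\|\sigma)=-\ev{\log\Delta(\sigma/\f')}_\xi\,.
\end{equation}
We set $S(\xi\|\Om)_M=S(\f\|\om)$, and refer to \cite{OP} for the properties of the relative entropy.

Say that a family of contractions $w(t)$ has \emph{rate} $m\in\RR$ at $\xi$ if $(\xi,w(t)\xi)=1+imt+o(t)$ as $t\to0$. The following is a form of the Leibniz rule of \cite[Sect.~2.1]{HL25}.

\begin{lemma}\label{rate}
Rates add under products. If $\ev{A}_\xi$ is well-defined, then $e^{itA}$ has rate $m$ at $\xi$ iff $\ev{A}_\xi=m$.
\end{lemma}
\begin{proof}
If $w$ has a rate, then $\|(w(t)-1)\xi\|^2$ and $\|(w(t)^*-1)\xi\|^2$ are $o(t)$. So $(\xi,(w_1-1)(w_2-1)\xi)=o(t)$, which gives the first assertion.

If $e^{itA}$ has rate $m$, then $(\xi,e^{itA/n}\xi)^n\to e^{imt}$. Hence the averages of independent samples of the spectral measure converge in law to $m$, and $m=\ev{A}_\xi$ by the strong law of large numbers. The converse follows by dominated convergence.
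\end{proof}

\subsection{Comparison of states}
Given states $\f,\sigma$ of a unital $C^*$-algebra $\C$, we define their \emph{tail function}
\[
h(y)=\|(\f-e^y\sigma)_+\|=\sup\big\{\f(a)-e^y\sigma(a):\ 0\le a\le1\big\}\,,\qquad y\ge0\,.
\]
It is decreasing, with values in $[0,1]$. The monotonicity of the relative entropy, applied to the measurement $\{a,1-a\}$, gives the first of the inequalities
\begin{equation}\label{markov}
\f(a)\log\frac1{\sigma(a)}\le S(\f\|\sigma)+1\,,\qquad y\,h(y)\le S(\f\|\sigma)+1\,,
\end{equation}
and the second one follows from it. For matrix algebras, the next lemma is due to Datta and Renner \cite{DR}.

\begin{lemma}\label{cut}
For every $y\ge0$, there is a contraction $g\in\C^{**}$ with
\[
\f(g^*\cdot g)\le e^y\sigma\,,\qquad \Re\,\f(g)\ge1-h(y)\,.
\]
If $\C$ is a von Neumann algebra and $\f,\sigma$ are normal, one can take $g\in\C$.
\end{lemma}
\begin{proof}
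Represent $M=\C^{**}$, or $M=\C$, in standard form. Put $\chi=e^y\sigma$ and $\psi=\chi+(\f-\chi)_+$, and let $\xi_\f,\xi_\chi,\xi_\psi$ be the representatives in the natural cone. As $\f,\chi\le\psi$, there are contractions $k',g'\in M'$ with $\xi_\f=k'\xi_\psi$ and $\xi_\chi=g'\xi_\psi$.

Set $g=Jg'J$. Then $g\xi_\psi=\xi_\chi$, so $g\xi_\f=k'\xi_\chi$, which gives the first inequality. The inequality $\|\xi_\psi-\xi_\chi\|^2\le\|\psi-\chi\|=\psi(1)-\chi(1)$ shows that $(\xi_\psi,\xi_\chi)\ge\chi(1)$. Therefore
\[
\f(1-\Re g)\le\psi(1-\Re g)=\psi(1)-(\xi_\psi,\xi_\chi)\le h(y)\,.\qedhere
\]
\end{proof}

We also need a rough version of Frenkel's integral formula \cite{Fr}.

\begin{lemma}\label{tail}
$S(\f\|\sigma)\le2+4\int_0^\infty h(y)\,dy$.
\end{lemma}
\begin{proof}
For $t>0$, let $q(t)$ be the infimum of $\f(z^*z)+t^{-1}\sigma(xx^*)$ over $x+z=1$. Kosaki's formula \cite[Thm.~5.11]{OP} gives $S(\f\|\sigma)\le\int_0^1(1-q(t))\,dt/t$. With $g$ as in Lemma \ref{cut},
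\[
1-h(y)\le|\f(g^*z)|+|\f(g^*x)|\le\f(z^*z)^{1/2}+\big(e^y\sigma(xx^*)\big)^{1/2}.
\]
So $(1-h(y))^2\le(1+te^y)\,q(t)$, whence $1-q(t)\le2h(y)+te^y$. Take $t=e^{-2y}$ and integrate.
\end{proof}

\subsection{Correlations and positivity of the energy}
Let $M_1,M_2$ be commuting von Neumann algebras on $\H$, and $\pi$ the representation $a\otimes b\mapsto ab$ of $M_1\otimes_{\max}M_2$. We denote by $h_{M_1,M_2}$ the tail function of the states $\om\circ\pi$ and $\sigma=\om\otimes\om$. Their relative entropy is the \emph{mutual information} $I(M_1:M_2)$.

The next proposition is our main tool: if the energy is positive, one can halve the tail function by shrinking the algebras a little. It plays the role of the approximate ground state projections in the area law for spin chains \cite{Ha}.

\begin{proposition}\label{amp}
Let $H\ge0$ be selfadjoint with $H\Om=0$, and let $N_1,N_2$ be von Neumann algebras with $e^{itH}N_ke^{-itH}\subset M_k$ for $|t|\le\delta$. Let $0<\eta\le1/2$ and $s\ge\delta>0$, and suppose that
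\begin{equation}\label{mix}
\|e^{-sH}X^\circ\Om\|^2\le\om(X)/64
\end{equation}
for all $X\in N_1\vee N_2$ with $0\le X\le1$ and $\om(X)\le2\eta$. Then
\[
h_{M_1,M_2}(y)\le\eta\quad\Longrightarrow\quad h_{N_1,N_2}(y+12s/\delta)\le\eta/2\,.
\]
\end{proposition}
\begin{proof}
Suppose the implication fails. Then there is $Z\in N_1\otimes_{\max}N_2$, $0\le Z\le1$, such that $X=\pi(Z)$ and $p=\om(X)$ satisfy
\[
\eta<2p\,,\qquad e^y\sigma(Z)<e^{-12s/\delta}p\,.
\]
Since $p\le\eta+e^y\sigma(Z)$, we have $p\le2\eta$, so \eqref{mix} applies to $X$.

Lemma \ref{cut} gives a contraction $g\in M_1\vee M_2$ with $\Re\,\om(g)\ge1-\eta$ and $\om(g^*\pi(\cdot)g)\le e^y\sigma$ on $M_1\otimes_{\max}M_2$. Note that $\|g^\circ\Om\|^2\le2\eta<4p$ and $\|X^\circ\Om\|^2\le p$. The function
\[
F(z)=(X\Om,e^{izH}g\Om)=p\,\om(g)+(X^\circ\Om,e^{izH}g^\circ\Om)
\]
is holomorphic for $\Im z>0$, continuous up to the real line, and bounded by $3p$. By \eqref{mix}, $|F(is)|\ge p/2-p/4=p/4$.

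For real $|t|\le\delta$, the translate of $Z$ belongs to $M_1\otimes_{\max}M_2$ and has the same expectation in $\sigma$. Hence
\[
|F(t)|^2\le p\,\om(g^*e^{-itH}Xe^{itH}g)\le p\,e^y\sigma(Z)\le p^2e^{-12s/\delta}.
\]
The harmonic measure of $[-\delta,\delta]$ at $is$ is $\frac2\pi\arctan\frac\delta s\ge\frac{\delta}{2s}$. The two constants theorem then gives $|F(is)|\le3p\,e^{-3}<p/4$, a contradiction.
\end{proof}

\subsection{Abstract entropy inequalities}
We now bound the von Neumann entropy by a modular energy and a correlation term. The use of a purifying system is as in \cite{BC13}. We identify a density matrix with its state.

\begin{proposition}\label{abs}
Let $\B,N$ be commuting von Neumann algebras, with $\Om$ cyclic and separating for $N$. Let $\rho$ be a density matrix of finite rank $n$, with eigenvalues $p_i>0$ and unit eigenvectors $\xi_i$, such that $\rho\le\lambda\om$ on $\B'$. Then $\sqrt{p_i}\,\xi_i=v_i\Om$ with $v_i\in\B$, $\|v_i\|^2\le\lambda$, and
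\[
S(\rho)\le\ev{\log\Delta_N}_\rho+\Gamma(\lambda)\,,
\]
where
\begin{equation}\label{Gamma}
\Gamma(\lambda)=\log\lambda+2+4\int_0^\infty\min\{1,\lambda h_{\B,N}(y)\}\,dy\,.
\end{equation}
\end{proposition}
\begin{proof}
Let $\Psi=\sum_i\sqrt{p_i}\,\xi_i\otimes e_i\in\H\otimes\CC^n$, let $\psi$ be its state, and $\tau$ the restriction of $\psi$ to the matrix algebra $\MM_n$. Define $Vb'\Om=(b'\otimes1)\Psi$ for $b'\in\B'$, and $V=0$ on $(\B'\Om)^\perp$. Then $\|V\|^2\le\lambda$, and the components $v_i$ of $V$ belong to $\B$. In particular $\xi_i\in N'\Om\subset D(\Delta_N^{-1/2})$, so $\ev{\log\Delta_N}_\rho$ is well-defined.

Put $M=N'$, and indicate restrictions of states by subscripts. The commutant of $M\otimes\MM_n$ is $N\otimes1$. For a normal state $\chi$ of $M$ we have $\Delta(\chi\otimes\tau/\rho_N)=\Delta(\chi/\rho_N)\otimes{\rm diag}(p_i)$. If the support of $\chi$ contains that of $\rho_M$, formula \eqref{Sdef} thus gives
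\begin{equation}\label{pur}
S(\psi\|\chi\otimes\tau)=S(\rho)-\ev{\log\Delta(\chi/\rho_N)}_\rho\,.
\end{equation}
The same holds with $M$ and $N$ interchanged. As $\Delta(\rho_M/\rho_N)$ and $\Delta(\rho_N/\rho_M)$ are inverse to each other on their support, we get
\begin{align}
2S(\rho)&=S(\psi\|\rho_M\otimes\tau)+S(\psi\|\rho_N\otimes\tau)\nonumber\\
&\le S(\psi\|\om_M\otimes\tau)+S(\psi\|\om_N\otimes\tau)\,.\label{two}
\end{align}
The inequality follows from the chain rule \cite[Thm.~5.15]{OP} for the conditional expectation ${\rm id}\otimes\tau$.

Since $\rho_N\le\lambda\om_N$, we have $\Delta(\rho_N/\om_M)\le\lambda\Delta_N$. By \eqref{pur} and the operator monotonicity of the logarithm (see \cite[Sect.~2.1]{L25}), the first term in \eqref{two} is at most $S(\rho)+\ev{\log\Delta_N}_\rho+\log\lambda$.

For the second term, consider the completely positive contraction $\Phi:\MM_n\to\B$, $\Phi(m)=\lambda^{-1}V^*(1\otimes m)V$. For $b\in N$,
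\[
\psi(b\otimes m)=\lambda\,\om(\Phi(m)b)\,,\qquad\om(b)\tau(m)=\lambda\,\om(\Phi(m))\,\om(b)\,.
\]
So the tail function of $\psi$ and $\om_N\otimes\tau$ is at most $\min\{1,\lambda h_{\B,N}\}$, and Lemma \ref{tail} concludes the proof.
\end{proof}

The following lemma will allow us to replace a wedge by a large ball.

\begin{lemma}\label{strip}
Let $M$ and $N\subset M'$ be von Neumann algebras with $\Om$ cyclic for both, and $\Delta,J$ the modular data of $M$. Let $v\in M$, $v\ne0$, satisfy $J\Delta^{it}v\Delta^{-it}J\in N$ for $|t|\le t_0$. Put $\xi=v\Om/\|v\Om\|$, $q=\|v^*\Om\|/\|v\Om\|$ and $\kappa=\tanh\pi t_0$. If $\ev{\log\Delta}_\xi$ is finite, then
\[
\kappa\,\ev{\log\Delta_N}_\xi\le-\ev{\log\Delta}_\xi+(1-\kappa)\log q^2\,.
\]
\end{lemma}
\begin{proof}
Let $w$ be holomorphic in the strip $0<\Re z<1/2$, real on the real axis, with $2\Re w$ the harmonic measure of the segment $\Sigma=\{\frac12+it:|t|\le t_0\}$. For $\alpha\to0^+$,
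\[
w(\alpha)=\frac12\int_{-t_0}^{t_0}\frac{\sin2\pi\alpha}{\cosh2\pi t+\cos2\pi\alpha}\,dt=\kappa\alpha+o(\alpha)\,.
\]
With $A=\min(\Delta_N,n)$, the function
\[
F(z)=q^{2w(z)-2z}\,(\xi,A^{w(z)}\Delta^z\xi)
\]
is bounded and holomorphic in the strip. It is continuous up to the boundary, except at the endpoints of $\Sigma$. Off $\Sigma$, its boundary values have modulus at most $1$, because $\|\Delta^{1/2}\xi\|=q$. The same holds on $\Sigma$: with $b=J\Delta^{it}v\Delta^{-it}J\in N$, we have
\[
\|A^{1/2}\Delta^{1/2+it}v\Om\|\le\|\Delta_N^{1/2}b^*\Om\|=\|b\Om\|=\|v\Om\|\,.
\]
Hence $|F|\le1$ in the strip.

Now $\ev{\log A}_\xi$ is finite, as $\xi\in D(\Delta_N^{-1/2})$. So $\ev{A^\alpha}_\xi=1+\alpha\ev{\log A}_\xi+o(\alpha)$ and $\|(A^\alpha-1)\xi\|^2=o(\alpha)$, and likewise for $\Delta$. It follows that
\[
F(\alpha)=1+\alpha\big(\kappa\ev{\log A}_\xi+\ev{\log\Delta}_\xi-(1-\kappa)\log q^2\big)+o(\alpha)\,.
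\]
The coefficient of $\alpha$ cannot be positive, and we let $n\to\infty$.
\end{proof}

\subsection{Nets with a stress-energy tensor}\label{nets}
From now on, $\A$ is a local, Poincar\'e covariant net of von Neumann algebras on the Minkowski spacetime $\RR^{1+d}$, $d\ge2$. The translations $U(x)$ have positive energy, $P$ is the Hamiltonian, and $\alpha_x={\rm Ad}\,U(x)$. We make the usual assumptions:
\begin{itemize}
\item $\Om$ spans the translation invariant vectors, and is cyclic for the algebra of every double cone;
\item the modular group and conjugation of a wedge algebra act as the boosts and the reflection of the wedge \cite{BW75}.
\end{itemize}
A \emph{ball} is a ball $B$ in the time zero hyperplane, and $\A(B)$ is the algebra of its causal envelope. We denote by $B^r$ the concentric ball with radius increased by $r$.

We say that $\A$ \emph{has a stress-energy tensor} if there is a translation covariant, $\H$-valued tempered distribution $f\mapsto T(f)\Om$, where $T$ stands for the momentum density $T_{01}$, that satisfies the following Ward identity. Let $B_1,B_2$ be balls and $f(x)=f_0(x_0)f_1({\bf x})$ a real test function with compact support. Suppose that ${\rm supp}f_0\subset(-\tau,\tau)$, $\int f_0=1$, and that $f_1=1$ on $B_1^\tau$ and $f_1=0$ on $B_2^\tau$. Then
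\begin{equation}\label{ward}
i\frac{d}{ds}\,\om\big(\alpha_{se_1}(a)\,b\big)\Big|_{s=0}=(T(f)\Om,ab\,\Om)-((ab)^*\Om,T(f)\Om)
\end{equation}
for all $a\in\A(B_1)$, $b\in\A(B_2)$. This is the vacuum expectation of the statement that $T(f)$ generates the translations on $\A(B_1)$ and commutes with $\A(B_2)$.

By covariance, the energy-momentum distribution of $T(f)\Om$ is $|\hat f|^2d\nu$, for a measure $\nu$ on the closed forward light cone. We set
\begin{equation}\label{c}
c=\sup_{E>0}\,E^{-2d-2}\,\nu\{p_0\le E\}
\end{equation}
and assume that $c<\infty$. This says that $T$ scales at most with its canonical dimension. The number $c$ does not depend on the unit of length.

In the following, $K$ denotes constants that may change from line to line. They depend on $d$ and on the geometric configuration at hand, but \emph{never on the net or on the state}.

The next lemma is a relative of the cluster estimates of \cite{AHR}.

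\begin{lemma}\label{low}
Let $B_1,B_2$ be balls of radius at most $1$, in any position, and $X\in\A(B_1)\vee\A(B_2)$ selfadjoint. Then, with $K$ depending only on $d$,
\[
\|(1+sP)^{-d}X^\circ\Om\|^2\le Ks^{1-d}\,\|X^\circ\Om\|^2\,,\qquad s>0\,.
\]
\end{lemma}
\begin{proof}
Let $\mu$ be the energy-momentum distribution of $\xi=X^\circ\Om$. We may assume $\|\xi\|=1$. We have $2i\,\Im(\xi,U(t,{\bf x})\xi)=\om([X,\alpha_{(t,{\bf x})}(X)])$. By locality, for $0\le t\le1$ this vanishes unless $\bf x$ lies in one of three fixed balls of radius $3$. Integrate over $t\in[0,1]$, and over $\bf x$ against the Gaussian with Fourier transform $e^{-|{\bf p}|^2/E^2}$, whose maximum is $KE^d$. We get
\[
\int e^{-|{\bf p}|^2/E^2}\,\frac{1-\cos p_0}{p_0}\,d\mu(p)\le KE^d\,.
\]
As $|{\bf p}|\le p_0$, it follows that $\mu\{E/2<p_0\le E\}\le KE^{d-1}$ for $E\le1$. Since $d\ge2$ and $\mu\{0\}=0$, summing over dyadic intervals gives $\mu\{p_0\le E\}\le KE^{d-1}$. This is trivially true for $E>1$ too, and the lemma follows by integration.
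\end{proof}

In particular, there is $s_0\ge1$, depending only on $d$, such that \eqref{mix} holds with $H=P$ and $s=s_0$ for all such $X$ with $0\le X\le1$.

We finally recall the argument behind Longo's inequality, in the form that we need.

\begin{lemma}\label{wedges}
Let $\Delta_\pm$ be the modular operators of the wedges $W_\pm=\{R\pm x_1>|x_0|\}$. If $\xi\in D(\Delta_+^{1/2})\cap D(\Delta_-^{1/2})$ is a unit vector with finite energy, then $\ev{\log\Delta_\pm}_\xi$ are finite and
\[
-\ev{\log\Delta_+}_\xi-\ev{\log\Delta_-}_\xi\le4\pi R\,\ev{P}_\xi\,.
\]
\end{lemma}
\begin{proof}
The product $\Delta_-^{it}\Delta_+^{it}$ is a translation. Analytic continuation to $t=-i\beta$, as in \cite[Appendix]{L25}, gives for small $\beta>0$
\[
(\Delta_-^\beta\xi,\Delta_+^\beta\xi)=\big(\xi,e^{-2R\sin(2\pi\beta)P}U(x_\beta)\xi\big)=1-4\pi R\beta\ev{P}_\xi+o(\beta)\,,
\]
where $x_\beta$ is a spatial vector of length $2R(1-\cos2\pi\beta)$. Now use the Schwarz inequality and $\beta^{-1}\log\|\Delta_\pm^\beta\xi\|\to\ev{\log\Delta_\pm}_\xi\in[-\infty,\infty)$.
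\end{proof}

\section{Entropy/energy bounds}
\subsection{The vacuum mutual information}
We call a pair of balls $B_1,B_2$ \emph{split} if, for some $w>0$, the balls $B_1^w,B_2^w$ are disjoint and there is a type I factor between $\A(B_1^w)$ and $\A(B_2^w)'$.

\begin{theorem}\label{MI}
Let $B_1,B_2$ be balls with disjoint closures and $h=h_{\A(B_1),\A(B_2)}$.

$(a)$ If the pair is split, then $\int_0^\infty h(y)\,dy$ and $I(\A(B_1):\A(B_2))$ are finite.

$(b)$ If $\A$ has a stress-energy tensor, both quantities are at most $K(1+c)$, where $K$ depends only on $d$ and on the pair of balls up to similarity.
\end{theorem}
\begin{proof}
By Lemma \ref{tail}, it suffices to estimate $\int h$. Choose the unit of length and $w>0$ so that $B_1^w,B_2^w$ have radius at most $1$ and disjoint closures. We may assume that $B_1$ is centered at the origin and $B_2$ on the positive $x_1$-axis. For $0\le r\le w$, consider on $\A(B_1^r)\otimes_{\max}\A(B_2^r)$ the states
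\[
\om_x(a\otimes b)=\om\big(a\,\alpha_{xe_1}(b)\big)\,,\quad 0\le x<\infty\,,\qquad\om_\infty=\om\otimes\om\,.
\]
Let $h_{r,x}$ be the tail function of $\om_x$ and $\om_\infty$, so that $h=h_{0,0}$. By Proposition \ref{amp} and Lemma \ref{low}, for all finite $x$, $0<\delta\le r$ and $0<\eta\le1/2$,
\begin{equation}\label{step}
h_{r,x}(y)\le\eta\quad\Longrightarrow\quad h_{r-\delta,x}(y+12s_0/\delta)\le\eta/2\,.
\end{equation}

Suppose that $h_{w/2,0}(y_0)\le1/2$. Applying \eqref{step} successively with $\delta=w/4j^2$, $j=1,\dots,n$, we find $h(y_0+Kn^3)\le2^{-n-1}$ for all $n$. Therefore
\begin{equation}\label{y0}
\int_0^\infty h(y)\,dy\le y_0+K\,,
\end{equation}
and it remains to find $y_0$.

$(a)$ For small $w$, the state $\om_0$ is normal on $\A(B_1^w)\,\bar\otimes\,\A(B_2^w)$, where $\om_\infty$ is normal and faithful. So $h_{w,0}(y)\to0$ as $y\to\infty$, and $y_0$ exists.

$(b)$ We first show that the path $x\mapsto\om_x$ has finite length in norm. Let $Z$ be a selfadjoint element of the algebraic tensor product, with $r=w$ and $\|Z\|\le1$. Let $X$ be its image under $a\otimes b\mapsto a\,\alpha_{xe_1}(b)$. By translation invariance and \eqref{ward},
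\[
\Big|\frac{d}{dx}\om_x(Z)\Big|\le2\,|(T(f)\Om,X^\circ\Om)|
\]
for every $f$ that is admissible in \eqref{ward} for the pair $B_1^w$, $B_2^w+xe_1$. For $x\le4$ we use a fixed $f$, and obtain the bound $K\sqrt c$.

For $x\ge4$ we use $f^{(x)}=x^{-1}f(\cdot/x)$. Here $f=f_0f_1$ is fixed, with ${\rm supp}f_0\subset(-\frac18,\frac18)$, $f_1=1$ for $|{\bf x}|\le\frac12$, and $f_1=0$ for $|{\bf x}|\ge\frac34$. The Fourier transform of $f^{(x)}$ is $x^d\hat f(xp)$, so \eqref{c} gives
\[
\|(1+xP)^d\,T(f^{(x)})\Om\|\le K\sqrt c/x\,.
\]
By Lemma \ref{low}, we then have for all $x\ge0$
\[
\Big|\frac{d}{dx}\om_x(Z)\Big|\le K\sqrt c\,(1+x)^{-(d+1)/2}\,,
\]
which is integrable because $d\ge2$. Moreover $\om_x\to\om_\infty$ pointwise, by the cluster property. So the path is norm continuous on $[0,\infty]$, with length at most $K\sqrt c$.

We can thus choose $\infty=x^{(0)}>x^{(1)}>\dots>x^{(n)}=0$, with $n\le K(1+\sqrt c)$, such that consecutive states are at distance at most $1/4$. Put $\delta=w/2n$, and start from $h_{w,\infty}(0)=0$. If $h_{r,x^{(k)}}(y)\le1/4$, then $h_{r,x^{(k+1)}}(y)\le1/2$, and \eqref{step} restores the bound:
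\[
h_{r-\delta,\,x^{(k+1)}}(y+12s_0/\delta)\le1/4\,.
\]
After $n$ steps we get $h_{w/2,0}(y_0)\le1/4$, with $y_0=24s_0n^2/w\le K(1+c)$. We conclude by \eqref{y0}.
\end{proof}

\subsection{Localized states}
Recall that a density matrix $\rho$ on $\H$ is localized in the ball $B$ if $\rho=\om$ on $\A(B)'$. Under Haag duality, this means that $\rho$ is the vacuum on the causal complement of $B$. All mixtures of vectors $v\Om$, with $v\in\A(B)$ an isometry, are localized. The following is our first main result.

\begin{theorem}\label{main}
Let $\A$ have a stress-energy tensor, and let $\e>0$. If $\rho$ is localized in a ball of radius $R$, then
\[
S(\rho)\le2\pi(1+\e)R\,\ev{P}_\rho+K(1+c)\,,
\]
where $K$ depends only on $d$ and $\e$.

If, instead, all pairs of balls with disjoint closures are split, the same holds with $K(1+c)$ replaced by a finite constant that depends on $\A$, $R$ and $\e$.
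\end{theorem}
\begin{proof}
We may assume that the ball $B$ is centered at the origin and that $\ev{P}_\rho<\infty$. Choose $R_1>R$ and $\kappa=\tanh\pi t_0>1/2$ such that $R_1/(2\kappa-1)\le(1+\e)R$. Let $W_\pm$ be the wedges of Lemma \ref{wedges}, with $R_1$ in place of $R$.

The modular group of $W_\pm$, for $|t|\le t_0$, followed by the modular conjugation, moves the causal envelope of $B$ within a compact subset of the open wedge $W'_\pm$. This subset lies in the causal envelope of a ball $B_\pm\subset W'_\pm$. Up to similarity, the pairs $B,B_\pm$ depend only on $\e$. Put $N_\pm=\A(B_\pm)$.

Let $\rho_n$ be the truncation of $\rho$ to its first $n$ eigenvectors $\xi_i$, multiplied by the normalizing factor $\lambda_n$, and let $p_i$ be its eigenvalues. Then $\rho_n\le\lambda_n\om$ on $\A(B)'$, and $\lambda_n\to1$. Proposition \ref{abs}, with $\B=\A(B)$, gives
\[
S(\rho_n)\le\ev{\log\Delta_{N_\pm}}_{\rho_n}+\Gamma_\pm(\lambda_n)\,.
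\]
It also gives $\sqrt{p_i}\,\xi_i=v_i\Om$, with $v_i\in\A(B)$ and $\|v_i^*\Om\|^2/\|v_i\Om\|^2\le\lambda_n/p_i$. By Lemma \ref{wedges}, we may apply Lemma \ref{strip} to each $v_i$. Averaging with the weights $p_i$,
\[
\kappa\,\ev{\log\Delta_{N_\pm}}_{\rho_n}\le-\ev{\log\Delta_\pm}_{\rho_n}+(1-\kappa)\big(S(\rho_n)+\log\lambda_n\big)\,.
\]
Hence
\[
(2\kappa-1)\,S(\rho_n)\le-\ev{\log\Delta_\pm}_{\rho_n}+\log\lambda_n+\Gamma_\pm(\lambda_n)\,.
\]
We take the mean over the two signs, use Lemma \ref{wedges}, and let $n\to\infty$:
\[
(2\kappa-1)\,S(\rho)\le2\pi R_1\ev{P}_\rho+\tfrac12\big(\Gamma_+(1)+\Gamma_-(1)\big)\,.
\]
Both assertions now follow from Theorem \ref{MI}.
\end{proof}

\subsection{Conformal nets}
Let now $\A$ be also conformally covariant, with a stress-energy tensor. By \cite{BGL}, $\A$ extends to the cylinder $\RR\times S^d$, covariantly under a representation $U$ of the universal cover $G$ of the conformal group. The double cones of the cylinder form a single $G$-orbit. They satisfy Haag duality, and their modular groups are one-parameter subgroups of $G$. We identify a cap of $S^d$ with its causal envelope. Two caps with disjoint closures are conformally equivalent to two balls, so Theorem \ref{MI} applies to them.

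\begin{corollary}\label{strict}
If $\rho$ is localized in a ball of radius $R$, then
\[
S(\rho)\le\pi(1+\e)R\,\ev{P}_\rho+K(1+c)\,,
\]
with $K$ depending only on $d$ and $\e$. In particular, there is $K_d$ such that Bekenstein's inequality \eqref{Bek} holds whenever $R\ev{P}_\rho\ge K_d(1+c)$.
\end{corollary}
\begin{proof}
By scaling, let $(1+\e)R=1$, and let $\Delta$ be the modular operator of the concentric unit ball $B_1$. In the M\"obius group of the time axis we have
\[
e^{i\sinh(\pi t)\tilde P}=e^{i\tanh(\pi t/2)P}\,\Delta^{it}\,e^{i\tanh(\pi t/2)P}\,,
\]
where $\tilde P\ge0$ generates special conformal transformations. If $\xi\in\A(B_1)\Om$ is a unit vector with finite energy, $\ev{\log\Delta}_\xi$ is finite by \cite[Cor.~2.11]{L25}. Comparing rates by Lemma \ref{rate}, we get $-\ev{\log\Delta}_\xi\le\pi\ev{P}_\xi$. Now apply Proposition \ref{abs} to the truncations $\rho_n$, with $N=\A(B_1)'$, and use Theorem \ref{MI}.
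\end{proof}

We turn to arbitrary states. Let $L_0\ge0$ be the conformal Hamiltonian, that is, the generator of the time translations of the cylinder. On a sphere of radius $R$, the energy is $L_0/R$. As in every positive energy representation of $G$, each generator $Y$ is relatively bounded by $L_0$, with universal constants. Thus
\begin{equation}\label{gen}
|Y|\le K(1+L_0)\,,\qquad U(g)L_0U(g)^*\le K(1+L_0)\,,
\end{equation}
uniformly for $Y$ and $g$ in compact sets. The following auxiliary inequality does not involve the stress-energy tensor, and is proved in Appendix \ref{app}.

\begin{proposition}\label{LS}
For every double cone $O$ and every unit vector $\xi$,
\[
S(\xi\|\Om)_{\A(O)}\le K\,\ev{1+L_0}_\xi\,,
\]
where $K$ depends only on $d$ and $O$.
\end{proposition}

By \eqref{markov}, a local event that is very rare in the vacuum is then rare in all states of moderate energy. So \eqref{mix} holds with a small $s$ when $\eta$ is small, and this makes the tail function decay exponentially.

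\begin{proposition}\label{exp}
Let $h$ be the tail function for two caps with disjoint closures. Then
\[
h\big(K(1+c+n)\big)\le2^{-n}\,,\qquad n=0,1,2,\dots
\]
Consequently, the quantity \eqref{Gamma} satisfies $\Gamma(\lambda)\le K(1+c+\log\lambda)$ for $\lambda\ge1$.
\end{proposition}
\begin{proof}
Enlarge both caps by $w\in(0,1]$, keeping their closures disjoint. They are then contained in a single cap $O$.

Let $X\in\A(O)$, with $0\le X\le1$ and $\om(X)\le2^{1-j}$. For a unit vector $\zeta$, put $\xi=e^{-sL_0}\zeta$. By \eqref{markov} and Proposition \ref{LS},
\[
(j-1)\,(\xi,X\xi)\le K\,(\xi,(1+L_0)\xi)\le K(1+1/s)\,.
\]
So there are constants $j_0,K_1\ge1$ such that $\|X^{1/2}e^{-s_jL_0}\|\le1/8$ for $j\ge j_0$, with $s_j=K_1/j$. Then
\[
\|e^{-s_jL_0}X^\circ\Om\|\le\|e^{-s_jL_0}X\Om\|\le\om(X)^{1/2}/8\,,
\]
which is \eqref{mix} with $H=L_0$, $s=s_j$ and $\eta=2^{-j}$.

By Theorem \ref{MI}, the tail function of the enlarged caps is at most $2^{-j_0}$ at some $y\le K(1+c)$. Given $n>j_0$, apply Proposition \ref{amp} for $j=j_0,\dots,n-1$, shrinking the caps each time by $\delta_j=w/(2\sqrt{jn})\le s_j$. The total shrinking is at most $w$, while $y$ increases by
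\[
\sum_j\frac{12s_j}{\delta_j}\le\frac{24K_1}{w}\sum_{j\le n}\sqrt{n/j}\le Kn\,.\qedhere
\]
\end{proof}

We can now prove our second main result.

\begin{theorem}\label{all}
Let $\A$ be a conformal net with a stress-energy tensor, in $d\ge2$ space dimensions. There are constants $\beta,K$, depending only on $d$, such that
\[
\log\Tr e^{-\beta L_0}\le K(1+c)\,.
\]
Hence every density matrix $\rho$ on $\H$ satisfies
\[
S(\rho)\le\beta\,\ev{L_0}_\rho+K(1+c)\,.
\]
\end{theorem}
\begin{proof}
Let $E\ge1$, and let $\Pi\le\chi_{[0,E]}(L_0)$ be a projection of finite rank $n\ge4$. We shall show that
\begin{equation}\label{count}
\log n\le K(E+c)\,.
\end{equation}
This implies the first assertion, and the second one follows by the Gibbs variational principle.

Let $O_1\subset O_2\subset O_3$ be concentric caps with angular radii $\frac12,1,\frac32$. Put $\rho=\Pi/n$ and $\tau=10^{-4}$. By Proposition \ref{LS} and convexity, $S(\rho\|\om)\le KE$ on $\A(O_3)$. By \eqref{markov} and Lemma \ref{cut}, there is a contraction $g\in\A(O_3)$ such that
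\[
g\rho g^*\le e^{KE}\om\ \ \text{on }\A(O_3)\,,\qquad\|(g-1)\rho^{1/2}\|_2^2\le2\tau\,.
\]
To control the energy, fix a smooth probability density $f$ supported in $[-\tau,\tau]$ and set
\[
\Psi=\int f(t)\,e^{itL_0/E}g\rho^{1/2}\,dt\,,\qquad\tilde\rho=\Psi\Psi^*/\|\Psi\|_2^2\,.
\]
Then $\|\Psi-\rho^{1/2}\|_2\le\sqrt{2\tau}+\tau$, so $\|\Psi\|_2^2\ge1/2$ and $\|\tilde\rho-\rho\|_1\le1/2$. The decay of $\hat f$ gives $\ev{L_0}_{\tilde\rho}\le KE$. The time translations in the integral move $O_2$ within $O_3$, so $\tilde\rho\le2e^{KE}\om$ on $\A(O_2)$, by the triangle inequality.

We apply Proposition \ref{abs} to the finite rank state $\tilde\rho$, with $\B=\A(O_2')$ and $N=\A(O_1)$. By \eqref{gen} and Proposition \ref{exp},
\[
S(\tilde\rho)\le\ev{\log\Delta_N}_{\tilde\rho}+\Gamma(2e^{KE})\le K(E+c)\,.
\]
On the other hand, the spectral projection of $\tilde\rho$ for the eigenvalues above $4/n$ has rank at most $n/4$. Its probability is at most $1/4$ in $\rho$, hence at most $1/2$ in $\tilde\rho$. So $S(\tilde\rho)\ge\frac12\log(n/4)$, and \eqref{count} follows.
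\end{proof}

\section{Final comments}
The additive term in Theorem \ref{main} cannot be $o(c)$, whatever the coefficient of the energy. Let $u\in\A(B)$ be a non-scalar unitary such that $u\Om$ has finite energy. Mixing $u\Om$ into the vacuum with a small weight $p$ gives a localized state with energy of order $p$ and entropy of order $p\log(1/p)$, cf.~\cite{P08}. So $S-\gamma RE>0$ for any given $\gamma$, if $p$ is small. In the $n$-fold tensor product of the theory, both this difference and $c$ are multiplied by $n$.

Strict localization is not essential. If $\rho\le\lambda\om$ on $\A(B)'$, which is the approximate localization considered in \cite{HL25}, the proof of Theorem \ref{main} gives the same bound with additive term $\lambda K(1+c)$.

The assumption $d\ge2$ is needed in Theorem \ref{all}. The net on $\RR^{1+1}$ constructed in \cite{MTW} is diffeomorphism covariant, yet its conformal Hamiltonian has infinitely many eigenvalues in a bounded interval.

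Our results have two limitations. First, we have not shown that one can take $\beta=2\pi$ in Theorem \ref{all}. One expects much more, namely the Stefan--Boltzmann bound $\log\Tr e^{-\beta L_0}\le Kc\,\beta^{-d}$ for all $\beta>0$, but our method does not reach high temperatures. Second, the Ward identity and the finiteness of $c$ are hypotheses. They hold for free scalar fields and are expected for theories with conformal limits at short and long distances, but we have not verified them in the constructed interacting models.

\appendix
\section{Appendix}\label{app}
We prove Proposition \ref{LS}. The idea is that a fast variation of the relative entropy of a small region allows one to extract energy from it. This cannot happen in many disjoint regions at once.

Let $M$ be a von Neumann algebra with $\Om$ cyclic and separating, and $\xi$ a unit vector giving the states $\f$ on $M$ and $\f'$ on $M'$. The Connes cocycles $u_s=(D\om:D\f)_s\in M$ and $u'_s=(D\om':D\f')_s\in M'$ are partial isometries that preserve the norm of $\xi$. They satisfy
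\begin{equation}\label{coc}
u_s\xi=\Delta(\om/\f')^{is}\xi=\Delta_M^{is}\,u'_s\xi\,,
\end{equation}
see \cite[Sect.~2]{HLq} and \cite[App.~A]{CF}. If $\ev{\log\Delta_M}_\xi$ is finite, \eqref{coc} and Lemma \ref{rate} give the sum rule of \cite{CF,HL25},
\begin{equation}\label{sum}
S(\xi\|\Om)_M=S(\xi\|\Om)_{M'}-\ev{\log\Delta_M}_\xi\,,
\end{equation}
where the two entropies are both finite or both infinite. By \eqref{coc}, neither of them changes if $\xi$ is replaced by $u_s\xi$.

We shall use the following theorem of Ceyhan and Faulkner \cite{CF}. \emph{Let $Y\ge0$, with $Y\Om=0$ and $M(x)=e^{ixY}Me^{-ixY}\subset M$ for $x\ge0$. Suppose that $\ev{Y}_\xi$, $S(\xi\|\Om)_{M(x)}$ and $S(\xi\|\Om)_{M(x)'}$ are finite for all $x$. Then, for almost every $x$, the cocycle $u'_s$ of $M(x)'$ satisfies}
\begin{equation}\label{CF}
\ev{Y}_{u'_s\xi}=m+e^{-2\pi s}\big(\ev{Y}_\xi-m\big)\,,\qquad 2\pi m=-\partial_xS(\xi\|\Om)_{M(x)}\,.
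\end{equation}

For $p<q<p+1$, let $O(p,q)$ be the double cone with tips at times $p,q$ over the north pole of $S^d$. The line over the pole is preserved by a subgroup $G_0\subset G$, which acts on it as the cover of the M\"obius group, with $L_0$ generating the translations.

In the next lemma, $\xi$ is a unit vector in $\A(O_0)\Om\cap D(L_0^{1/2})$, for some double cone $O_0$, and $S(O)=S(\xi\|\Om)_{\A(O)}$. Then $S(O_0')$ is finite. By \eqref{gen}, \eqref{sum} and Haag duality, finiteness passes to causal complements, hence both down and up along inclusions. So $S(O)$ is finite for all double cones. For $O\subset\tilde O$, we also get from \eqref{sum}
\[
0\le S(\tilde O)-S(O)\le\ev{\log\Delta_{\A(O)}}_\xi-\ev{\log\Delta_{\A(\tilde O)}}_\xi\,.
\]
Thus $S(gO(p,q))$ is locally Lipschitz in $(p,q)$, uniformly for $g$ in compact subsets of $G$. We define, almost everywhere, the non-negative functions
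\[
a(g;p,q)=\partial_qS(gO(p,q))\,,\qquad b(g;p,q)=-\partial_pS(gO(p,q))\,.
\]

\begin{lemma}\label{work}
Let $C\subset G$ be compact. For almost all $(p,q)$,
\[
\int_C\big(\sqrt a-\sqrt b\,\big)^2dg\le K\,(q-p)^d\,\ev{1+L_0}_\xi\,.
\]
\end{lemma}
\begin{proof}
Take first $g=1$, and put $M=\A(O(p,q))$. Let $Y_p\ge0$ be the parabolic generator of $G_0$ that fixes $q$ and moves $p$ forward with unit speed. Let $Y_q\ge0$ be the one that fixes $p$ and moves $q$ in the same way. The generator $L_0-Y_p-Y_q$ fixes both tips, so it is a multiple of $\log\Delta_M$.

Apply \eqref{CF} to $M$ and $Y_p$, using \eqref{coc} and $\Delta_M^{-is}Y_p\Delta_M^{is}=e^{2\pi s}Y_p$. Apply it also to $M'$ and $Y_q$, noting that $2\pi\ev{Y_q}_\xi=a-\partial_qS(O(p,q)')$ by \eqref{sum}. For almost all $(p,q)$, we obtain
\[
\ev{Y_p}_{u_s\xi}=\ev{Y_p}_\xi+(e^{2\pi s}-1)\frac b{2\pi}\,,\qquad
\ev{Y_q}_{u_s\xi}=\ev{Y_q}_\xi+(e^{-2\pi s}-1)\frac a{2\pi}\,.
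\]
As $Y_p+Y_q$ is conjugate to a multiple of $L_0$, it follows that $u_s\xi\in D(L_0^{1/2})$. By \eqref{sum}, $\log\Delta_M$ has the same expectation in $u_s\xi$ as in $\xi$. Hence
\begin{equation}\label{gain}
\sup_s\big(\ev{L_0}_\xi-\ev{L_0}_{u_s\xi}\big)=\frac1{2\pi}\big(\sqrt a-\sqrt b\,\big)^2\,.
\end{equation}

Choose $n\ge(q-p)^{-d}/K$ rotations $k_i$ of $S^d$ such that the regions $k_iO(p,q)$ have mutually spacelike closures. One choice serves for each dyadic range of $q-p$. Let $v_i$ be the cocycle of the $i$-th region, at any parameter $s_i$, and $v=v_1\cdots v_n$. Then $v\xi$ is a unit vector. By locality, for small $t$,
\[
v^*e^{itL_0}v=\Big(\prod_i v_i^*e^{itL_0}v_i\,e^{-itL_0}\Big)\,e^{itL_0}\,.
\]
Lemma \ref{rate} gives
\[
0\le\ev{L_0}_{v\xi}=\ev{L_0}_\xi-\sum_i\big(\ev{L_0}_\xi-\ev{L_0}_{v_i\xi}\big)\,.
\]
Put $D=(\sqrt a-\sqrt b)^2$. Replacing $\xi$ by $U(g)^*\xi$, and using \eqref{gain} and \eqref{gen}, we find
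\[
\sum_iD(gk_i;p,q)\le K\,\ev{1+L_0}_\xi
\]
almost everywhere, for $g$ in a compact set. We may enlarge $C$ to be invariant under right multiplication by rotations. Integrating over $C$ then gives the lemma, as $G$ is unimodular.
\end{proof}

\noindent{\bf Proof of Proposition \ref{LS}.}
Fix $\gamma\in G_0$ with $\gamma(0)=0$ and $\gamma''(0)\ne0$. Choose a small $r_0>0$ such that
\begin{equation}\label{gam}
|\gamma'(q)^{-1/2}-\gamma'(p)^{-1/2}|\ge(q-p)/K\,,\qquad-r_0\le p<q\le r_0\,.
\end{equation}
Let $C$ be a compact neighbourhood of the identity of $G$. We take it so small that the regions $gO(-r_0,r_0)$, $g\in C$, all contain a double cone $O_1$ and are all spacelike to a double cone $O_0$.

Suppose first that $\xi=z\Om\in D(L_0^{1/2})$, with $z\in\A(O_0)$, and put $E=\ev{1+L_0}_\xi$. As $gO(p,q)=g\gamma^{-1}O(\gamma p,\gamma q)$, Lemma \ref{work} for the sets $C$ and $C\gamma^{-1}$ shows that both
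\[
\sqrt a-\sqrt b\qquad\text{and}\qquad\gamma'(q)^{-1/2}\sqrt a-\gamma'(p)^{-1/2}\sqrt b
\]
have squared norm at most $K(q-p)^dE$ in $L^2(C)$. By \eqref{gam}, and since $d\ge2$,
\[
\int_C(a+b)\,dg\le K(q-p)^{d-2}E\le KE\,.
\]
Thus the function $F(p,q)=\int_CS(gO(p,q))\,dg$ has Lipschitz constant at most $KE$ on the triangle in \eqref{gam}.

On $\A(gO(-r,r))$, $g\in C$, the state $\f$ of $\xi$ satisfies $\f\le\|z\|^2\om$ and $\f(X)-\om(X)=(z^*z\Om,X^\circ\Om)$. By Lemma \ref{low}, rescaled, $\|\f-\om\|\to0$ on this algebra as $r\to0$. Lemma \ref{tail} then gives $\lim_{r\to0}S(gO(-r,r))\le2$. Therefore
\[
|C|\,S(O_1)\le F(-r_0,r_0)\le2|C|+KE\,,
\]
that is, $S(O_1)\le KE$, with $K$ independent of $z$.

The space $\A(O_0)\Om\cap D(L_0)$ is a core for $L_0$. Indeed, by the cyclicity of $\Om$ for smaller double cones, its closure in the graph norm contains $\hat f(L_0)\H$ for all test functions $f$ with small support. By the lower semicontinuity of the relative entropy, the inequality extends to all unit vectors $\xi$. Finally, it passes from $O_1$ to every double cone by covariance and \eqref{gen}.\qed

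\end{document}
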